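\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}
\newcommand{\sq}{\mathsf q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

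\title[Vlasov--Poisson in a rough Kraichnan field]{Strong well-posedness and anomalous
entropy production for the Vlasov--Poisson system in a rough Kraichnan field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the three-dimensional Vlasov--Poisson system, attractive or repulsive, in an
external Gaussian force field which is white in time and has spatial regularity
$\alpha\in(0,1/4)$. For every bounded initial datum with a finite velocity moment of order
$m>2+16\alpha$, we prove global strong existence and pathwise uniqueness among all bounded
finite-energy weak solutions. We then prove the dissipative anomaly predicted by the theory
of the phase-space entropy cascade. If a collision term $\nu\Delta_v$ is added, the solutions
converge strongly as $\nu\to0$, but the mean entropy production stays bounded away from zero,
for every nonzero datum and on every time interval. We also find the exact Sobolev
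regularity threshold of the collisionless solutions. The main tool is a hypoelliptic
version of the anomalous regularization estimate used by Bagnara, Galeati and Maurelli for
the generalised SQG equations.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Preliminaries and main result}
The density $f_t(x,v)\ge0$ on $\R^3\times\R^3$ of a collisionless plasma, or of a
self-gravitating gas, solves the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho_f,\quad
\rho_f=\int f\dd v,\quad K(x)=\pm\frac{x}{4\pi|x|^3}.
\end{equation}
The natural classes of data are
\[
\cX_m=\big\{f\ge0:\ \|f\|_{\cX_m}:=\|f\|_{L^\infty}+\|\jb v^mf\|_{L^1}<\infty\big\},
\]
where $m=2$ corresponds to finite energy. The Cauchy theory can be summarized as follows.
\begin{enumerate}
\item[i)] Smooth compactly supported data have global classical solutions \cite{Pf}.
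\item[ii)] Data in $\cX_2$ have global weak solutions \cite{Ar}. For data in $\cX_m$ with
$m>2$, there are solutions which remain in $\cX_m$ \cite{LP,Pa}.
\item[iii)] The uniqueness criteria require some regularity of $f_0$ \cite{LP,Ng}, or a
density $\rho_f$ which is bounded \cite{Lo} or has slowly growing $L^p$ norms as
$p\to\infty$ \cite{Mi,CISS}. In $\cX_m$ one only has $\rho_f\in L^{1+m/3}$. Non-uniqueness
of weak solutions was recently announced in \cite{NU}; see \cite{Ia} for the forced equation
in one dimension.
\end{enumerate}

It is natural to ask whether a random force makes the weak solutions in ii) pathwise unique.
For finitely many point charges in one dimension, Delarue, Flandoli and Vincenzi \cite{DFV}
showed that noise restores well-posedness. We treat the three-dimensional PDE
\begin{equation}\label{SVP}
\dd f+(v\cdot\nabla_xf+E\cdot\nabla_vf)\dd t+\circ\dd W\cdot\nabla_vf=\nu\Delta_vf\dd t,
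\qquad E=K*\rho_f .
\end{equation}
The case of main interest is $\nu=0$. We allow $\nu\in[0,1]$ in order to study the
collisionless limit. The field $W=W_t(x)$ is centred Gaussian, with
$\E[W_t(x)\otimes W_{t'}(y)]=(t\wedge t')Q(x-y)$ and
\begin{equation}\label{Q}
Q(x)=\int_{\R^3}\sq(l)e^{il\cdot x}\dd l,\qquad
\sq(l)=\jb l^{-3-2\alpha}\Big(\kappa_1\frac{l\otimes l}{|l|^2}
+\kappa_2\Big(I-\frac{l\otimes l}{|l|^2}\Big)\Big).
\end{equation}
Here $\kappa_1,\kappa_2\ge0$ are fixed and not both zero. For $\kappa_2=0$, $W$ is an
electrostatic field. All particles feel the same field, so for $\nu=0$ every $L^p$ norm of
$f$ is formally conserved.

A \emph{finite-energy solution} is a distributional solution with
$\sup_{t\le T}\|f_t\|_{\cX_2}<\infty$ almost surely (Definition \ref{def}).

\begin{theorem}\label{main}
Let $T<\infty$ and assume that
\begin{equation}\label{par}
0<\alpha<\frac14,\qquad m>2+16\alpha .
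\end{equation}
For every $\nu\in[0,1]$ and $f_0\in\cX_m$, equation \eqref{SVP} has a probabilistically
strong finite-energy solution on $[0,T]$, and $\E\sup_{t\le T}\|f_t\|_{\cX_m}^q<\infty$ for
all $q<\infty$. Pathwise uniqueness holds among all finite-energy solutions starting
from $f_0$.

If $\nu_i\to\nu$ in $[0,1]$, and if $f_0^i$ is bounded in $\cX_m$ and converges narrowly to
$f_0$, then the corresponding solutions satisfy
\begin{equation}\label{conv}
\lim_{i\to\infty}\E\int_0^T\|f^i_t-f_t\|_{L^2}^2\dd t=0 .
\end{equation}
\end{theorem}

\begin{remark}
Some comments on the statement are in order.
\begin{itemize}
\item Every $m>2$ is allowed if $\alpha$ is small. The noise may be arbitrarily weak and the
datum arbitrarily large.
\item Competing solutions are not assumed to have higher moments, to be Lagrangian, or to
satisfy an energy inequality.
\item In \eqref{conv}, weak convergence of the data gives strong convergence of the
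solutions.
\item We do not cover $m=2$ or $\alpha\ge1/4$, and we do not claim that the constant $16$ is
optimal.
\end{itemize}
\end{remark}

\subsection{Main ideas of the proof}
We start from the method of Bagnara, Galeati and Maurelli \cite{BGM}, which builds on
\cite{CM,GGM}. One follows the mean square of a \emph{negative} Sobolev norm of the
difference of two solutions. Rough transport noise contributes a coercive term of higher
order, and this term absorbs the nonlinearity. Two difficulties arise for \eqref{SVP}.

The first is that the noise is degenerate, since it depends on $x$ and acts on $v$. Let
$(k,\eta)$ be dual to $(x,v)$. For the linear equation with $\nu=0$, the derivative of
$\E\int\psi|\hat f|^2$ is $\E\int\cL\psi\,|\hat f|^2$, where
\begin{equation}\label{L}
\cL=\cJ-k\cdot\nabla_\eta,\qquad
\cJ\psi(k,\eta)=\int\eta\cdot\sq(l)\eta\,\big[\psi(k+l,\eta)-\psi(k,\eta)\big]\dd l .
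\end{equation}
The jump operator $\cJ$ does not move $\eta$, and it vanishes at $\eta=0$. Coercivity must
therefore come from its interplay with free streaming. The two parts of $\cL$ balance when
$|\eta|\sim|k|^\gamma$. Throughout the paper,
\begin{equation}\label{exp}
\gamma=\frac{1+2\alpha}3\in\Big(\frac13,\frac12\Big),\qquad
s=1-2\gamma=\gamma-2\alpha=\frac{1-4\alpha}3 .
\end{equation}
Let $\cH^a$ be the Sobolev space with Fourier weight $(1+|k|+|\eta|^{1/\gamma})^a$. We build
explicit supersolutions of $\cL$, and from them an equivalent norm on $\cH^{-\alpha}$ whose
dissipation controls $\cH^s$. Thus any adapted source $\dv_vg$ with $g\in L^2$ produces a
solution of positive regularity.

The second difficulty is the singularity of $E$, which is little better than $L^{15/4}$ when
$m$ is close to $2$. The gain of $s$ derivatives is too small to multiply by such a field at
a fixed time. We show instead that $E$ is in $L^r_t$ along every straight line, uniformly,
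for $r<(6+m)/(6-m)$. On the other hand, the linear estimate yields $b$ derivatives along
straight lines for every $b<s/(2\gamma)$. The product can be estimated when $b=1/r$, and
this is possible precisely under \eqref{par}.

\subsection{Anomalous entropy production}
A basic prediction of kinetic plasma turbulence is that entropy production does not vanish
with the collision frequency, because fluctuations cascade to small scales in $x$ and $v$
\cite{Sch,Ey}. The Vlasov equation with a white-in-time electric field was proposed as a
solvable model of this cascade in \cite{AS,Na}. Those works treat, at a physical level of
rigour, a linear one-dimensional equation in which the field is prescribed. We prove the
prediction for the nonlinear system \eqref{SVP}.

\begin{theorem}\label{anom}
Assume \eqref{par} and let $f_0\in\cX_m$ be nonzero. Let $f^\nu$ be the solution of
\eqref{SVP} and set $f=f^0$. For all $0\le t_0<t_1\le T$ the following hold.
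\begin{enumerate}
\item[a)] $\E\|f_{t_1}\|_{L^2}^2<\E\|f_{t_0}\|_{L^2}^2$.
\item[b)] $\displaystyle\liminf_{\nu\to0}\ \nu\,\E\int_{t_0}^{t_1}
\|\nabla_vf_t^\nu\|_{L^2}^2\dd t>0$.
\item[c)] The family $(f^\nu)_{\nu\in[0,1]}$ is bounded in $L^2(\Omega\times(0,T);\cH^a)$
for every $a<(1-\alpha)/3$, whereas
$f\notin L^2(\Omega\times(t_0,t_1);\cH^{(1-\alpha)/3})$.
\end{enumerate}
\end{theorem}

Since $f^\nu\le\|f_0\|_{L^\infty}$, part b) also bounds from below the Boltzmann entropy
production $\nu\,\E\iint|\nabla_vf^\nu|^2/f^\nu$. The threshold in c) amounts to
$(1-\alpha)/3$ derivatives in $x$ and $(1-\alpha)/(1+2\alpha)$ in $v$, however smooth or
rough $f_0$ is. The cascade here is driven by the external field. We make no claim about
anomalous dissipation for the deterministic system.

\subsection{Review of existing literature}
We group the closest works by theme.

\emph{Kraichnan noise.} Coghi and Maurelli \cite{CM} discovered the gain of regularity in
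negative norms and used it for the 2D Euler equations. It was developed in
\cite{GGM,BGM,BG}. For anomalous dissipation and sharp regularity of passive scalars see
\cite{Ro,DGP}, and for 2D active scalars see \cite{GLP}. In these works the noise acts in
every direction of the state space.

\emph{Stochastic kinetic equations.} Bedrossian and Papathanasiou \cite{BP} proved local
well-posedness of the periodic stochastic Vlasov--Poisson system, for regular data and
spatially regular noise. Linear kinetic equations with an irregular deterministic force and
a spatially constant noise are studied in \cite{FFPV}. Such a noise cannot help for
\eqref{SVP}, because passing to an accelerated frame removes it. We know of no earlier proof
of pathwise uniqueness in $\cX_m$, or of a dissipative anomaly, for \eqref{SVP}.

\emph{Deterministic tools.} The mixed term $k\cdot\eta$ in our supersolution comes from
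hypocoercivity \cite{Vi}. The regularity along free trajectories follows the pattern of
\cite{Ho,Bo}. We measure it in a Bourgain-type norm and combine it with velocity averaging
\cite{GLPS}. Our multipliers are variants of those in the moment lemma \cite{LP2,GJP} and in
the interaction Morawetz inequality \cite{CKSTT}. Integrating the field along trajectories
is the idea behind \cite{Pf,Pa}. Recent deterministic work on moments includes \cite{Wa,Wu}.
For us, propagation of moments is an auxiliary step, which we need for arbitrary weak
solutions of the stochastic equation.

\subsection{Structure of the paper}
Section \ref{s:pre} describes the noise and defines solutions, and Section \ref{s:ex}
constructs them. Section \ref{s:apr} contains the bounds on the moments and on the field.
Section \ref{s:un} proves the regularization estimate and uniqueness. Section \ref{s:an}
proves \eqref{conv} and Theorem \ref{anom}. Three elementary lemmas are in Appendix
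\ref{app}.

\subsection{Notation}
We write $\jb v=(1+|v|^2)^{1/2}$, $\|\cdot\|$ for the $L^2$ norm, and $\hat f(k,\eta)$ for
the unitary Fourier transform on $\R^6$. The space $\cM$ consists of the finite nonnegative
measures on $\R^6$ with the narrow topology, that is, convergence against bounded continuous
functions. Constants in $\lesssim$ and $\asymp$ may depend on $T$, $\kappa_1$, $\kappa_2$
and the exponents, but never on $\nu$. The letters $R,U\ge1$ and $\ell\le1$ denote powers of
$2$. Filtrations satisfy the usual conditions, and initial data are deterministic.

\section{Preliminaries}\label{s:pre}

\subsection{Structure of the noise}
Let $(e_j)$ be an orthonormal basis of $L^2(\R^3;\R^3)$ made of Schwartz functions, and set
$\sigma_j(x)=\int\sq(l)^{1/2}\hat e_j(l)e^{il\cdot x}\dd l$. These fields are real, and
bounded together with all their derivatives. By Parseval's identity and isotropy,
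\[
\sum_j\sigma_j(x)\otimes\sigma_j(y)=Q(x-y),\qquad Q(0)=2c_0I,\quad c_0>0 .
\]
We take $W=\sum_j\sigma_jW^j$ with independent Brownian motions $W^j$. For a vector field
$h$ and a function $\zeta\in L^2$ on $\R^6$, the covariance formula gives
\begin{gather}
\sum_j\Big|\int\sigma_j\cdot h\Big|^2\le6c_0\|h\|_{L^1}^2,\qquad
\sum_j\|\sigma_j\cdot h\|^2=2c_0\|h\|^2,\label{N1}\\
\sum_j|\eta\cdot\widehat{\sigma_j\zeta}(k,\eta)|^2
=\int\eta\cdot\sq(l)\eta\,|\hat\zeta(k-l,\eta)|^2\dd l\quad\text{a.e.}\label{N2}
\end{gather}
The It\^o correction in \eqref{SVP} is $\frac12\sum_j(\sigma_j\cdot\nabla_v)^2=c_0\Delta_v$.
As usual for rough noise, the It\^o form serves as the definition of the equation. We put
$c_\nu=c_0+\nu$.

\subsection{Properties of the nonlinearity and notion of weak solutions}
Splitting the integrals at an optimal radius gives the classical bounds
\begin{equation}\label{interp}
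\Big\|\int\jb v^jf\dd v\Big\|_{L^{\frac{m+3}{j+3}}}\lesssim\|f\|_{\cX_m}\quad(0\le j\le m),
\qquad
\big\||x|^{-2}*\rho\big\|_{L^\infty}\lesssim\|\rho\|_{L^\infty}^{2/3}\|\rho\|_{L^1}^{1/3}.
\end{equation}
Hence $\|f\|_{\cX_2}$ controls $\rho_f$ in $L^1\cap L^{5/3}$. By the
Hardy--Littlewood--Sobolev (HLS) inequality, it also controls $E$ in $L^2\cap L^{15/4}$, and
$Ef$ in $L^1$. Let $\cG=v\cdot\nabla_x+E\cdot\nabla_v+c_\nu\Delta_v$.

\begin{definition}\label{def}
Fix a filtered probability space on which the $W^j$ are independent Brownian motions. A
finite-energy solution of \eqref{SVP} is an adapted process $f\ge0$, with paths continuous
in the sense of distributions, such that $\sup_{t\le T}\|f_t\|_{\cX_2}<\infty$ a.s.\ and
\begin{equation}\label{weak}
\dd\jb{f,\varphi}=\jb{f,\cG\varphi}\dd t+\sum_j\jb{f,\sigma_j\cdot\nabla_v\varphi}\dd W^j
\qquad\text{for all }\varphi\in C_c^\infty(\R^6).
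\end{equation}
It is strong if it is adapted to the augmented filtration of $(W^j)_j$.
\end{definition}

\begin{remark}\label{tests}
The function $(\jb v^2+|E_t|)f_t$ is a.s.\ bounded in $L^1$. By cutoffs and dominated
convergence, \eqref{weak} extends to smooth $\varphi(t,x,v)$ which are bounded with bounded
derivatives, with $\partial_t+\cG$ in place of $\cG$. In particular, mass is conserved.
It\^o's product rule and the density of sums of tensor products give
\begin{equation}\label{two}
\begin{split}
\dd\jb{f\otimes f,\Psi}={}&\jb{f\otimes f,(\cG+\cG')\Psi+Q(x-x'):\nabla_v\nabla_{v'}\Psi}\dd t\\
&+\sum_j\jb{f\otimes f,\sigma_j(x)\cdot\nabla_v\Psi+\sigma_j(x')\cdot\nabla_{v'}\Psi}\dd W^j
\end{split}
\end{equation}
for $\Psi\in C_c^\infty(\R^{12})$, where $\cG'$ acts on $(x',v')$. The same cutoffs extend
\eqref{two} to smooth $\Psi$ whose derivatives of order $0$, $1$ and $2$ are
$O(\jb v\jb{v'})$, provided that $|\nabla_v\Psi|\lesssim\jb{v'}$ and
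$|\nabla_{v'}\Psi|\lesssim\jb v$.
\end{remark}

\section{Weak existence}\label{s:ex}

This section is a standard compactness argument. Let $K^\delta$ be the convolution of $K$
with a radial mollifier at scale $\delta$, and let $B$ be a Brownian motion on an auxiliary
probability space. The regularized system is
\begin{equation}\label{reg}
\begin{gathered}
\dd X=V\dd t,\qquad
\dd V=(K^\delta*\rho_f)(X)\dd t+\sum_{j\le1/\delta}\sigma_j(X)\dd W^j+\sqrt{2\nu}\dd B,\\
(X_0,V_0)=(x,v),\qquad f_t=\E_B\big[(X_t,V_t)_\#f_0\big].
\end{gathered}
\end{equation}

\begin{theorem}\label{ex}
Let $\delta_i\to0$ and $\nu_i\to\nu$, and let $f_0^i\to f_0$ narrowly with
$\|f_0^i\|_{\cX_2}\le C_0$. Let $f^i$ be the corresponding solutions of \eqref{reg}. The
laws of $(f^i,(W^j)_j)$ are tight in $C([0,T];\cM)\times C([0,T])^{\mathbb N}$. Every limit
point is the law of a finite-energy solution with datum $f_0$, which satisfies
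\begin{equation}\label{energy}
\|f_t\|_{L^\infty}\le\sup_i\|f_0^i\|_{L^\infty},\qquad
\E\sup_{t\le T}\|f_t\|_{\cX_2}^q\le C(q,C_0)\quad\text{for all }q<\infty .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Regular approximations.} The coefficients of \eqref{reg} are smooth and Lipschitz. The
usual contraction argument \cite{CF} gives a unique solution $f$, adapted to $W$. The It\^o
and Stratonovich forms agree and the vector fields are divergence free, so the flow preserves
Lebesgue measure \cite{Ku}. Thus $0\le f_t\le\|f_0\|_{L^\infty}$. Moreover \eqref{weak}
holds with $K^\delta$ in place of $K$, with the truncated sum, and with
$\frac12\sum_{j\le1/\delta}(\sigma_j\cdot\nabla_v)^2$ in place of $c_0\Delta_v$.

Write $K^\delta=-\nabla G^\delta$, where $G^\delta$ is the mollified Coulomb potential, and
let $\mathcal K_t=\int\jb v^2f_t$. By It\^o's formula and \eqref{N1}, the process
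$\mathcal K_t+\jb{\rho_f,G^\delta*\rho_f}$ has a bounded drift, and its martingale part has
quadratic variation at most $C\int_0^t\mathcal K$. By HLS and \eqref{interp},
\[
|\jb{\rho_f,G^\delta*\rho_f}|\lesssim\|\rho_f\|_{L^{6/5}}^2
\le\|\rho_f\|_{L^1}^{7/6}\|\rho_f\|_{L^{5/3}}^{5/6}\le C\mathcal K_t^{1/2}.
\]
After localization, the Burkholder--Davis--Gundy (BDG) and Young inequalities give
\eqref{energy} for $f^i$, for either sign of $K$.

\emph{Tightness.} We have
$\int|K^\delta*\rho_f|^{3/2}\rho_f\lesssim\|\rho_f\|_{L^{5/3}}^{5/2}$. So, under
$\P\otimes\P_B\otimes f_0^i$, the drift part of $V$ is bounded in mean in $W^{1,3/2}(0,T)$.
Its martingale part has bounded coefficients, and the initial laws are tight. Hence the laws
of $(X,V)$ are tight in $C([0,T];\R^6)$. Random measures of bounded mass are tight if their
mean measures are tight \cite[proof of Proposition 2.2]{Sz}. We apply this to the laws of
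$(X,V)$ given $W$. Taking time marginals is a continuous operation, so $f^i$ is tight in
$C([0,T];\cM)$.

\emph{Passage to the limit.} By Skorokhod's theorem we may assume almost sure convergence.
The limiting $W^j$ are Brownian motions for the filtration generated by the limit processes,
and \eqref{energy} passes to the limit by lower semicontinuity. For each $t$, $f_t^i\to f_t$
narrowly and weakly-$*$ in $L^\infty$. The kernel $K$ is the sum of a function in
$C_0(\R^3)$ and a function with arbitrarily small $L^1$ norm. Hence
$K^{\delta_i}*\rho_{f^i_t}\to E_t$ in $L^1_{\rm loc}$, and the drift in \eqref{weak}
converges by dominated convergence.

Each stochastic integrand converges pointwise in $t$. Its square is at most
$C_\varphi\|\sigma_j\|_{L^2(O)}^2$ for a fixed ball $O$, and this is summable in $j$. So the
integrands converge in $L^2(0,T;\ell^2)$. Together with the uniform convergence of the
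Brownian motions, this implies convergence in probability of the stochastic integrals
\cite[Lemma 2.1]{DGT}.
\end{proof}

\section{A priori bounds for finite-energy solutions}\label{s:apr}

In this section $f$ is any finite-energy solution with $f_0\in\cX_m$, $m>2$. We fix a
stopping time $\tau\le T$ such that $\sup_{t\le\tau}\|f_t\|_{\cX_2}$ has moments of every
order. For indexed families, $Y\preceq Z$ means that a.s.\ $Y\le\Gamma Z$ for all values of
the indices. Here $\Gamma$ is one random variable, all of whose moments are bounded in terms
of the exponents, $T$, $\|f_0\|_{\cX_m}$ and the moments just mentioned. Define
\[
[f]_{r,t}=\sup_{y,u\in\R^3}\Big(\int_0^t
\big(|\cdot|^{-2}*\rho_{f_{t'}}\big)(y+t'u)^r\dd t'\Big)^{1/r}.
\]
By lower semicontinuity, the supremum may be restricted to rational $y,u$.

\begin{theorem}\label{apr}
We have $\sup_{t\le\tau}\|f_t\|_{\cX_m}\preceq1$. If $m<6$ and $2<r<\frac{6+m}{6-m}$, then
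also $[f]_{r,\tau}\preceq1$.
\end{theorem}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$.
Put $\chi_R(v)=\chi(\jb v/R)$ and, for $R\ge1/2$,
\[
M_R=\sup_{t\le\tau}\int_{\jb v\ge R}f_t,\qquad
J_R=\frac1R\int_0^\tau\!\!\int_{\jb v\ge R}|E|f .
\]
Note that $M_{1/2}=M_1$ and $J_{1/2}=2J_1$. We use the fields
$\ba_\ell(y)=y/\sqrt{\ell^2+|y|^2}$, which satisfy
\begin{equation}\label{convex}
|\ba_\ell|\le1,\qquad
D\ba_\ell(y)\ge\ell^2(\ell^2+|y|^2)^{-3/2}I\gtrsim\ell^{-1}\one_{|y|\le2\ell}\,I .
\end{equation}

\subsection{Velocity moments}

\begin{lemma}\label{flux}
We have $J_R\preceq R^{-3/2}$. If $a\ge3/2$ and $M_R+J_R\preceq R^{-a}$, then
$J_R\preceq R^{-a-1/20}$.
\end{lemma}

\begin{proof}
Suppose first only that $M_R\preceq R^{-a}$ with $a\ge2$. The shell $R\le\jb v<2R$ has
spatial density $\preceq R^3$ and mass $\preceq R^{-a}$. By \eqref{interp}, the convolution
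of this density with $|x|^{-2}$ is $\preceq R^{2-a/3}$. For each pair of shells, we apply
this bound to the slower one and the mass bound to the faster one. Summing over dyadic $L$
and $S$,
\[
RJ_R\preceq\sum_{S\ge R}S^{-a}\sum_{1\le L\le S}L^{2-a/3}\lesssim R^{-a+(2-a/3)_+}\log(2R).
\]
The case $a=2$ gives the first claim. The second claim follows when $a\ge13/4$.

Now let $3/2\le a\le13/4$. For $\ell\le1/R$ we apply \eqref{two} to
\[
\Psi=\chi_R(v)\chi_R(v')\,\ba_\ell(x-x')\cdot(v-v').
\]
This function is symmetric and supported where $\jb v,\jb{v'}\ge R/2$. It satisfies
\[
|\Psi|+R^2|\nabla^2_{v,v'}\Psi|\lesssim\jb v+\jb{v'},\qquad
|\nabla_v\Psi|\lesssim\jb{v'}/R .
\]
Also $\sup_{t\le\tau}\int_{\jb v\ge R/2}\jb vf_t\preceq R^{1-a}$. Therefore the boundary
terms, the force terms and the second order terms are all $\preceq R^{1-2a}$. By \eqref{N1},
the martingale $\fm^{R,\ell}$ has quadratic variation $\preceq R^{-4a}$. Lemma \ref{mart},
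applied to $R^{2a}\ell^{1/3}\fm^{R,\ell}$ with $q=2$, gives
$|\fm_\tau^{R,\ell}|\preceq R^{-2a}\ell^{-1/3}$. The remaining term comes from free
streaming, and its integrand is $\chi_R(v)\chi_R(v')\,(v-v')\cdot D\ba_\ell(x-x')(v-v')$.
By \eqref{convex},
\begin{equation}\label{mor}
\int_0^\tau\!\!\iint_{|x-x'|\le2\ell,\ \jb v,\jb{v'}\ge R}|v-v'|^2\,f\otimes f
\preceq\ell R^{1-2a}(R\ell)^{-1/3}.
\end{equation}

Set $F(y,v)=\ell^{-3}\one_{\jb v\ge R}\int_{|x-y|\le\ell}f\dd x$ and
$\varrho_\ell(y)=\int F\dd v$. Since $F\preceq1$, we have
$\varrho_\ell^{5/3}\preceq\int|v-v'|^2F(y,v)\dd v$ for every $v'$. Multiply by $F(y,v')$ and
integrate in $v'$, $y$ and $t$. Then \eqref{mor} yields
\[
\int_0^\tau\|\varrho_\ell\|_{L^{8/3}}^{8/3}\dd t\preceq\ell^{-2}R^{1-2a}(R\ell)^{-1/3}.
\]
Finally, $|x|^{-2}\le|x|^{-2}\one_{|x|>1/R}+4\sum_{\ell\le1/R}\ell^{-2}\one_{|x|\le\ell}$,
and the first term has $L^{5/2}$ norm $CR^{4/5}$. Hence
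\[
RJ_R\lesssim\int_0^\tau\Big(R^{4/5}\|\rho_f\|_{L^{5/3}}M_R
+\sum_{\ell\le1/R}\ell\,\|\rho_f\|_{L^{8/5}}\|\varrho_\ell\|_{L^{8/3}}\Big)\dd t
\preceq R^{\frac45-a}+R^{\frac18-\frac{3a}4}.
\]
For $a\le13/4$, both exponents are at most $1-a-1/20$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apr}, first part]
By Lemma \ref{flux}, $M_R+J_R\preceq R^{-a}$ holds for $a=3/2$. Assume it for some
$a\ge3/2$, and test the equation with $\chi_R$. The drift contributes at most
$C(J_{R/2}+R^{-2}M_{R/2})$. The martingale has quadratic variation $\preceq R^{-2a-2}$, so
by Lemma \ref{mart} it is $\preceq R^{-a-1/2}$ on $[0,\tau]$. With Lemma \ref{flux} we obtain
\begin{equation}\label{tail}
M_R+J_R\preceq\int_{\jb v\ge R/2}f_0+R^{-a-1/20}.
\end{equation}
Thus $a$ can be replaced by $\min(m,a+1/20)$. After finitely many steps,
\begin{equation}\label{tailm}
M_R+J_R\preceq R^{-m}.
\end{equation}
To conclude, multiply \eqref{tail} with $a=m$ by $R^m$ and sum over $R$.
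\end{proof}

\subsection{The field along straight lines}

\begin{proof}[Proof of Theorem \ref{apr}, second part]
For $U\ge2$ put $L=R\wedge U$, $S=R\vee U$ and
\[
n_\ell(t)=\int\one\big\{|x-y-tu|\le\ell,\ R\le\jb v<2R,\ U\le\jb{v-u}<2U\big\}f_t .
\]
This quantity also depends on $R,U,y,u$, and it vanishes unless $|u|\le4S$. We first show
that, for each $\eps\in(0,1)$,
\begin{equation}\label{tube}
\int_0^\tau n_\ell\dd t\preceq\frac{\ell R^{1-m}}{UL}\Big(\frac S\ell\Big)^\eps .
\end{equation}
Let $y',u'$ be points of the lattice $\frac{\ell}{2(1+T)}\mathbb Z^3$ nearest to $y,u$. Then
$|u'|\le5S$. On the set defining $n_\ell$ we have $|x-y'-tu'|\le2\ell$ and $|v-u'|\ge U/2$.
Fix $\psi\in C_c^\infty(\R^3;[0,1])$ equal to $1$ on the ball of radius $2+5T$, and test the
equation with
\[
\varphi=\chi_R(v)\,\psi\Big(\frac{x-y'}S\Big)\,
\frac{v-u'}{\sqrt{U^2+|v-u'|^2}}\cdot\ba_\ell(x-y'-tu').
\]
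By \eqref{convex}, the term in which $\partial_t+v\cdot\nabla_x$ falls on $\ba_\ell$ is
nonnegative, and it contributes at least $c(U/\ell)\int_0^\tau n_\ell$. The term in which it
falls on $\psi$ is $O(|v|\chi_R/S)$. Moreover
$|\nabla_v\varphi|+|\Delta_v\varphi|\lesssim L^{-1}\one_{\jb v\ge R/2}$. By \eqref{tailm},
these other drift terms and the boundary terms are $\preceq R^{1-m}/L$.

The martingale $\fm$ has $[\fm]_\tau\lesssim\int_0^\tau\beta_t(y')^2\dd t$, where
$\beta_t(y')$ is the mass of $f_t$ in $\{|x-y'|\le CS,\ \jb v\ge R/2\}$. Each point lies in
$O((S/\ell)^3)$ of these sets, and there are $O((S/\ell)^3)$ values of $u'$. Jensen's
inequality in time therefore gives, for $q\ge2$,
\[
\sum_{y',u'}[\fm]_\tau^{q/2}\preceq(S/\ell)^6R^{-mq}.
\]
Take $q=7/\eps$. Since $\sum_{R,U,\ell}\ell/S<\infty$, Lemma \ref{mart} applies to the family
$R^m(\ell/S)^\eps\fm$. It gives $|\fm_\tau|\preceq R^{-m}(S/\ell)^\eps$, and \eqref{tube}
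follows.

We also have $n_\ell\preceq\min((L\ell)^3,R^{-m})$. If $2\eps\le r-2$, this implies
\[
n_\ell^{r-1}\preceq(L\ell)^{2r-1+2\eps}R^{-m(r-2-2\eps)/3}.
\]
The assumption on $r$ says that $\vartheta:=m(r+1)/3-(2r-2)$ is positive. By \eqref{tube},
and since $m<6$,
\[
\int_0^\tau(\ell^{-2}n_\ell)^r\dd t
\preceq\ell^\eps S^{7\eps}\Big(\frac LR\Big)^{2r-2}\frac RU\,R^{-\vartheta}
\le\ell^\eps S^{7\eps-\min(\vartheta,1)}.
\]
For the last inequality, consider $U\le R$ and $U\ge R$ separately. If $\eps$ is small, the
$r$-th roots of the right side are summable over $R,U,\ell$. The particles with
$|x-y-tu|>1$ or $\jb{v-u}<2$ contribute at most $C\|f_t\|_{\cX_2}$ to the field, so
\[
(|\cdot|^{-2}*\rho_{f_t})(y+tu)\lesssim\|f_t\|_{\cX_2}+\sum_{R,\,U\ge2,\,\ell}\ell^{-2}n_\ell(t).
\]
Minkowski's inequality finishes the proof.
\end{proof}

\section{Uniqueness and stability}\label{s:un}

We assume \eqref{par} from now on. For uniqueness we may decrease $m$, so we suppose that
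$m<6$. Condition \eqref{par} is then equivalent to
$\frac{6-m}{6+m}<\frac s{2\gamma}=\frac{1-4\alpha}{2+4\alpha}$. Fix $b$, $\mu$ and $w$ by
\begin{equation}\label{bmu}
\frac{6-m}{6+m}<b<\frac s{2\gamma},\qquad\frac{2\mu+3}{m+3}=\frac{2+2b}3,\qquad w(v)=\jb v^\mu .
\end{equation}
Since $b<1/2$, we have $2\mu<m$. The lower bound on $b$ is equivalent to $2\mu>3-2b$.

\begin{theorem}\label{uniq}
Let $f^1,f^2$ be finite-energy solutions on the same filtered space, with the same $W$ and
$\nu$ and with data in $\cX_m$. For $\Lambda>\|f_0^1\|_{\cX_m}+\|f_0^2\|_{\cX_m}$ let
\[
\tau_\Lambda=T\wedge\inf\Big\{t:\ \sum_{i=1,2}\Big(\sup_{t'\le t}\|f^i_{t'}\|_{\cX_m}
+[f^i]_{1/b,t}\Big)>\Lambda\Big\}.
\]
Almost surely, $\tau_\Lambda=T$ for large $\Lambda$. Moreover
$\E\int_0^{\tau_\Lambda}\|wE^if^i\|^2\dd t<\infty$, and $\xi=f^1-f^2$ satisfies
\begin{equation}\label{stab}
\sup_{t\le T}\E\|w\xi_{t\wedge\tau_\Lambda}\|_{\cH^{-\alpha}}^2
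+\E\int_0^{\tau_\Lambda}\|w\xi_t\|_{\cH^s}^2\dd t\le C_\Lambda\|w\xi_0\|_{\cH^{-\alpha}}^2 .
\end{equation}
\end{theorem}

\subsection{Preparations}
We need a supersolution of $\cL$, a balance identity, the resulting linear estimate, and two
product estimates. For $A\ge1$ and $\eps_1,\eps_2\in(0,1]$, set
\begin{gather*}
N_A=\big(A^2+|k|^2+|\eps_1\eta|^{2/\gamma}\big)^{1/2},\\
P_A=N_A^{\gamma-1}+\eps_2\frac{k\cdot\eta}{N_A^2},\qquad
D_A=\frac{|\eta|^2}{N_A^{2\gamma}}+\frac{|k|^2}{N_A^2}.
\end{gather*}

\begin{lemma}\label{lyap}
There are $\eps_1,\eps_2$ and $A_0$ such that, uniformly in $A\ge A_0$,
\[
-\cL N_A^{\gamma-1}\asymp|\eta|^2N_A^{-2\gamma},\qquad
P_A\asymp N_A^{\gamma-1},\qquad-\cL P_A\asymp D_A .
\]
\end{lemma}

\begin{proof}
Let $\cJ_0$ be the operator $\cJ$ with $|l|^{-3-2\alpha}$ in place of $\jb l^{-3-2\alpha}$.
We use the classical one-dimensional identity (see \cite{Li})
\[
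(-\partial_t^2)^\alpha(1+t^2)^{\alpha-1/2}=c_\alpha(1+t^2)^{-\alpha-1/2},\qquad
c_\alpha>0,\quad0<\alpha<\tfrac12 .
\]
On any line in the variable $k$, the function $N_A^{2\alpha-1}$ is a positive multiple of a
translate and dilate of $(1+t^2)^{\alpha-1/2}$. The angular part of $\eta\cdot\sq(l)\eta$ is
even and nonnegative. Polar coordinates thus give $\cJ_0N_A^{2\alpha-1}\le0$.

Let $\vartheta=(1-\gamma)/(1-2\alpha)$, which is less than $1$ because $\alpha<1/4$. Define
$y_0$ by $y_0^\vartheta=(1-\vartheta)/2$. By concavity,
\[
y^\vartheta-1\le\vartheta(y-1)-\tfrac12(1-\vartheta)\one_{y\le y_0}\qquad(y\ge0).
\]
Take $y=(N_A(k+l,\eta)/N_A(k,\eta))^{2\alpha-1}$. Then $y\le y_0$ when $|l|\ge CN_A(k,\eta)$.
Integrating in $l$ and using $\gamma-1-2\alpha=-2\gamma$, we find
\[
\cJ_0N_A^{\gamma-1}\le-c_1|\eta|^2N_A^{-2\gamma},
\]
with $c_1>0$ independent of $A$ and $\eps_1$.

The increment of $N_A^{\gamma-1}$ from $k$ to $k+l$ is $O(|l|/N_A(k,\eta))$. This follows
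from the gradient bound if $|l|\le N_A/2$, and from $N_A^{\gamma-1}\le1$ otherwise. Since
$\int|l|\,(|l|^{-3-2\alpha}-\jb l^{-3-2\alpha})\dd l<\infty$, we get
\[
|(\cJ-\cJ_0)N_A^{\gamma-1}|\le C|\eta|^2N_A^{-1}\le CA^{-s}|\eta|^2N_A^{-2\gamma}.
\]
Next, $N_A|\nabla_\eta N_A|=\gamma^{-1}\eps_1^3|\eta|^2|\eps_1\eta|^{2/\gamma-3}$ and
$|\eps_1\eta|\le N_A^\gamma$. Hence
\begin{equation}\label{gradN}
|\nabla_\eta N_A|\le3\eps_1^3|\eta|^2N_A^{-2\alpha},\qquad
|k\cdot\nabla_\eta N_A^{\gamma-1}|\le3\eps_1^3|\eta|^2N_A^{-2\gamma}.
\end{equation}
Fixing $\eps_1$ small and $A_0$ large gives the lower bound in the first claim. The upper
bound follows from \eqref{gradN} and Lemma \ref{jump}.

Now $|\eta|\lesssim N_A^\gamma$, so $\psi=k\cdot\eta\,N_A^{-2}$ satisfies
$|\psi|+N_A|\nabla_k\psi|\lesssim N_A^{\gamma-1}$. Lemma \ref{jump} and \eqref{gradN} give
$\cL\psi=-|k|^2N_A^{-2}+O(|\eta|^2N_A^{-2\gamma})$. The other two claims follow for small
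$\eps_2$.
\end{proof}

We fix these constants, write $N=N_{A_0}$, and use the equivalent norm
$\|\zeta\|_{\cH^a}=\|N^a\hat\zeta\|$. For $A\ge A_0$,
\begin{equation}\label{DA}
N_A\asymp A+N,\qquad D_A\lesssim(1\wedge N/A)^{2\gamma},\qquad
D_A\gtrsim1\ \text{ if }N\ge A\vee2A_0 .
\end{equation}

Let $\tau\le T$ be a stopping time and let $\lambda\ge0$. In the next two statements, $\zeta$
is an adapted, weakly continuous, $L^2$-valued process. We assume that $\zeta_0$ is
deterministic, that $\sup_{t\le\tau}\|\zeta_t\|\in L^\infty(\Omega)$, and that
\begin{equation}\label{lin}
\dd\zeta+(v\cdot\nabla_x\zeta+\lambda\zeta-c_\nu\Delta_v\zeta)\dd t
=(\dv_vg+g_0)\dd t+(h-\nabla_v\zeta)\cdot\dd W
\end{equation}
on $[0,\tau]$, in the sense of distributions. The source $G=(g,g_0,h)$ is progressively
measurable, with $\E\int_0^\tau\|G\|^2\dd t<\infty$.

Put $\zeta_t^\sharp(x,v)=\zeta_t(x+tv,v)$. Its Fourier transform is
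$z_t(k,\eta)=\hat\zeta_t(k,\eta_t)$, where $\eta_t=\eta-tk$. Testing \eqref{lin} with
$\varphi(x-tv,v)$ shows that $\zeta^\sharp$ is an It\^o process in $H^{-2}(\R^6)$. So, in
$L^2$ of any bounded set of frequencies,
\begin{equation}\label{z}
\dd z=\big[-(\lambda+c_\nu|\eta_t|^2)z+i\eta_t\cdot\hat g+\hat g_0\big]\dd t+\sum_jY_j\dd W^j,
\end{equation}
where $Y_j=\widehat{\sigma_j\cdot h}-i\eta_t\cdot\widehat{\sigma_j\zeta}$ and all transforms
are evaluated at $(k,\eta_t)$.

\begin{lemma}\label{bal}
Let $\psi\ge0$ be of class $C^1$, with
$\psi+N|\nabla_k\psi|+N^\gamma|\nabla_\eta\psi|\le C_\psi N^{\gamma-1}$. Then
\[
\E\!\int\!\psi|\hat\zeta_\tau|^2+2\E\!\int_0^\tau\!\!\int(\lambda+\nu|\eta|^2)\psi|\hat\zeta|^2
=\int\!\psi|\hat\zeta_0|^2+\E\!\int_0^\tau\!\Big(\int\!\cL\psi\,|\hat\zeta|^2+\cR\Big)\dd t,
\]
where all terms are finite and
\[
\cR=2\re\int\psi\,\overline{\hat\zeta}\,(i\eta\cdot\hat g+\hat g_0)
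+\sum_j\int\psi\Big(|\widehat{\sigma_j\cdot h}|^2
-2\re\big(\overline{\widehat{\sigma_j\cdot h}}\ i\eta\cdot\widehat{\sigma_j\zeta}\big)\Big).
\]
\end{lemma}

\begin{proof}
If $\psi$ has compact support, apply It\^o's formula to $\int\psi(k,\eta_t)|z_t|^2$. The
stochastic integral is a square integrable martingale. The time derivative of the multiplier
produces $-k\cdot\nabla_\eta\psi$. By \eqref{N2} and $\int\sq=2c_0I$,
\[
\sum_j\int\psi|\eta\cdot\widehat{\sigma_j\zeta}|^2-2c_0\int\psi|\eta|^2|\hat\zeta|^2
=\int\cJ\psi\,|\hat\zeta|^2 .
\]
This proves the identity in that case.

In general, let $\psi_n=\psi\,\chi_0(N/n)$, where $\chi_0$ is smooth, nonincreasing, equal to
$1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $|\nabla_\eta N|\lesssim N^{1-\gamma}$, the
$\psi_n$ satisfy the hypothesis uniformly. By Lemma \ref{jump}, the functions $\cL\psi_n$ are
uniformly bounded, and they converge pointwise to $\cL\psi$. The terms of $\cR$ are dominated
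by \eqref{N1} and Lemma \ref{jump}, because $|\eta|N^{\gamma-1}\lesssim1$. We conclude by
dominated convergence on the right and monotone convergence on the left.
\end{proof}

Regularity along free trajectories is measured by
\[
\|\zeta\|_{X_\tau}=\|\one_{[0,\tau)}\zeta^\sharp\|_{H^b(\R;L^2(\R^6))}.
\]

\begin{proposition}[Hypoelliptic anomalous regularization]\label{key}
Let $\cD=\|\zeta_0\|_{\cH^{-\alpha}}^2+\E\int_0^\tau\|G\|^2\dd t$. There are constants
$\lambda_0$ and $C$, and a function $\epsilon(\lambda)$ tending to $0$ as $\lambda\to\infty$,
all independent of $\zeta,G,\tau,\nu$, such that for $\lambda\ge\lambda_0$
\begin{gather}
\E\|\zeta_\tau\|_{\cH^{-\alpha}}^2
+\E\int_0^\tau\big(\lambda\|\zeta\|_{\cH^{-\alpha}}^2+\|\zeta\|_{\cH^s}^2\big)\dd t\le C\cD,
\label{key1}\\
\E\|\zeta\|_{X_\tau}^2\le\epsilon(\lambda)\cD .\label{key2}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: regularity in phase space.} Let $A$ and $n$ range over $\{2^jA_0:j\ge0\}$, and
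put $\Phi_n=\sum_{A\le n}A^{2s}P_A$. Note that $2s+\gamma-1=-2\alpha$. Lemma \ref{lyap} and
\eqref{DA} give, uniformly in $n$,
\[
\Phi_n\asymp\phi_n:=(N\wedge n)^{2s}N^{\gamma-1}\le1,\qquad
\cL\Phi_n\le-c(N\wedge n)^{2s}+C\Phi_n .
\]
Also $\jb\eta\phi_n\lesssim(N\wedge n)^{2s}N^{-s}\le(N\wedge n)^s$. Apply Lemma \ref{bal}
with $\psi=\Phi_n$. By Cauchy--Schwarz, \eqref{N1} and Lemma \ref{jump},
\[
|\cR|\lesssim\|G\|\,\|\jb\eta\phi_n\hat\zeta\|+\|G\|^2
\lesssim\|G\|\,\|(N\wedge n)^s\hat\zeta\|+\|G\|^2 .
\]
The norm $\|(N\wedge n)^s\hat\zeta\|$ is bounded for fixed $n$, so Young's inequality lets us
absorb it. The term $C\Phi_n$ is absorbed when $\lambda$ is large. Since
$\phi_n\uparrow N^{-2\alpha}$, monotone convergence gives \eqref{key1}.

\emph{Step 2: regularity in time.} Let $Z_t=\one_{[0,\tau)}(t)z_t$. We claim that
\begin{equation}\label{incr}
\E\int_\R\|Z_{t+\delta}-Z_t\|^2\dd t\lesssim\delta^{s/\gamma}\cD\qquad(0<\delta\le1).
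\end{equation}
Put $S=\delta^{-1/(2\gamma)}$, so that $\delta^{s/\gamma}=S^{-2s}=\delta S^{4\alpha}$. Let
$O_t$ be the bounded deterministic set of $(k,\eta)$ for which
$N(k,\eta_t)\wedge N(k,\eta_{t+\delta})\le S$. By \eqref{key1}, the complement of $O_t$
contributes $O(S^{-2s}\cD)$ to \eqref{incr}. On $O_t$ we have
$\delta|k|\le S^{1-2\gamma}\le S^\gamma$, and therefore
\begin{equation}\label{low}
N(k,\eta_{t'})\lesssim S,\qquad\delta|\eta_{t'}|^2\lesssim1\qquad\text{for }t'\in[t,t+\delta].
\end{equation}
If $\lambda\delta\ge1$, then $O_t$ contributes at most
$CS^{2\alpha}\E\int_0^\tau\|\zeta\|_{\cH^{-\alpha}}^2\lesssim\delta S^{2\alpha}\cD$, which
suffices. If $\lambda\delta\le1$, write
\[
Z_{t+\delta}-Z_t=z_0\one_{t<0\le t+\delta}-z_\tau\one_{t<\tau\le t+\delta}
+\int_{[t,t+\delta]\cap[0,\tau]}\dd z .
\]
By \eqref{key1} and \eqref{low}, the first two terms contribute $O(\delta S^{2\alpha}\cD)$.
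For the third we use \eqref{z}, Cauchy--Schwarz in time and the It\^o isometry. By
\eqref{low}, its mean square in $L^2(O_t)$ is at most
\[
C\,\E\int_{[t,t+\delta]\cap[0,\tau]}\int_{O_t}
\Big((\lambda+|\eta_{t'}|^2)|z|^2+|\hat g|^2+|\hat g_0|^2+\sum_j|Y_j|^2\Big)\dd t'.
\]
Insert the factor $S^{4\alpha}N(k,\eta_{t'})^{-4\alpha}\gtrsim1$ and integrate in $t$. Use
$|\eta|N^{-2\alpha}\lesssim N^s$, and apply \eqref{N1} and Lemma \ref{jump} to the $Y_j$. The
result is at most
\[
C\delta S^{4\alpha}\,\E\int_0^\tau
\big(\lambda\|\zeta\|_{\cH^{-\alpha}}^2+\|\zeta\|_{\cH^s}^2+\|G\|^2\big)\dd t
\lesssim\delta S^{4\alpha}\cD .
\]
This proves \eqref{incr}.

Interpolation in \eqref{key1} gives $\E\int_\R\|Z\|^2\dd t\lesssim\lambda^{-\vartheta}\cD$
with $\vartheta=s/(s+\alpha)$. By the characterization of $H^b$ through differences,
\eqref{key2} holds with
\[
\epsilon(\lambda)=C\lambda^{-\vartheta}
+C\int_0^1\min(\lambda^{-\vartheta},\delta^{s/\gamma})\,\delta^{-1-2b}\dd\delta .
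\]
This tends to zero because $2b<s/\gamma$.
\end{proof}

The product estimates are pathwise.

\begin{lemma}\label{prod}
Let $f_t$ be bounded in $\cX_m$ for $t\le\tau$, and let $E=K*\rho_f$. With the norms on the
left taken in $L^2((0,\tau)\times\R^6)$,
\[
\|E\zeta\|\lesssim[f]_{1/b,\tau}\|\zeta\|_{X_\tau},\qquad
\|wf\,(K*\rho_{\zeta/w})\|\lesssim\sup_{t\le\tau}\|f_t\|_{\cX_m}\|\zeta\|_{X_\tau}.
\]
\end{lemma}

\begin{proof}
For the first bound, substitute $x=y+tv$. For fixed $(y,v)$, use H\"older's inequality in $t$
and the embedding $H^b(\R)\subset L^{2/(1-2b)}(\R)$.

For the second, let $\tilde\zeta(\omega,k,v)$ be the Fourier transform of
$\one_{[0,\tau)}\zeta$ in $(t,x)$. Then
$\|\zeta\|_{X_\tau}^2=\int\jb{\omega+k\cdot v}^{2b}|\tilde\zeta|^2$. Integrating first over
the directions orthogonal to $k$, we have
\[
\int_{\R^3}\frac{\dd v}{\jb v^{2\mu}|\omega+k\cdot v|^{2b}}
=\frac C{|k|^{2b}}\int_\R\frac{\dd v_1}{\jb{v_1}^{2\mu-2}\,\big|v_1+\omega/|k|\big|^{2b}}
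\lesssim|k|^{-2b},
\]
because $2b<1$ and $2\mu-2+2b>1$. Cauchy--Schwarz in $v$ now gives
$\|\rho_{\zeta/w}\|_{L^2(0,\tau;\dot H^b)}\lesssim\|\zeta\|_{X_\tau}$. By the Sobolev and HLS
inequalities, the same bound holds for $K*\rho_{\zeta/w}$ in $L^2(0,\tau;L^p)$, with
$p=6/(1-2b)$. By \eqref{bmu}, the exponent conjugate to $p/2$ is $(m+3)/(2\mu+3)$. By
\eqref{interp}, the norm of $\int w^2f^2\dd v$ with this exponent is at most
$C\|f\|_{\cX_m}^2$. H\"older's inequality completes the proof.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{uniq}]
The norms $\|f_t^i\|_{\cX_2}$ and $\|f_t^i\|_{\cX_m}$ are lower semicontinuous in $t$. Their
running suprema are therefore adapted, nondecreasing and left continuous, and so is
$[f^i]_{1/b,t}$. If such a process starts below a level, it is still at most that level at
its first passage time above it. Apply Theorem \ref{apr} up to the passage times of
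$\sup_{t'\le t}\|f_{t'}^i\|_{\cX_2}$. This shows that the sum defining $\tau_\Lambda$ is
a.s.\ finite at time $T$, which is the first claim. Fix $\tau=\tau_\Lambda$. At time $\tau$
the sum is at most $\Lambda$.

We record the effect of a weight. Suppose that
\[
\dd\xi+(v\cdot\nabla_x\xi-c_\nu\Delta_v\xi+\dv_vF)\dd t+\nabla_v\xi\cdot\dd W=0,
\]
and let $\varpi(v)>0$ be smooth with $|\nabla\varpi|+|\Delta\varpi|\lesssim\varpi$. Set
$\zeta=e^{-\lambda t}\varpi\xi$, $\tilde F=e^{-\lambda t}\varpi F$ and
$\beta=\nabla\varpi/\varpi$. Then $\zeta$ solves \eqref{lin} with
\[
g=-\tilde F-2c_\nu\beta\zeta,\qquad
g_0=\beta\cdot\tilde F+c_\nu\frac{\Delta\varpi}\varpi\zeta,\qquad h=\beta\zeta .
\]
In particular, $\|G\|\lesssim\|\tilde F\|+\|\zeta\|$. Note also that $\|wf_t^i\|\le\Lambda$
for $t\le\tau$, since $2\mu<m$.

\emph{Step 1: the flux of each solution is square integrable.} Take $\xi=f^i$, $F=E^if^i$ and
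$\varpi=w\jb{v/R}^{-\mu-2}$. The bounds on the derivatives of $\varpi$ are uniform in $R$.
Since $\varpi\in L^2_v$, $E^i\in L^2_x$ and $f^i\le\Lambda$, the quantity $\cD$ is finite.
Here $\tilde F=E^i\zeta$, so Lemma \ref{prod} and \eqref{key2} give
\[
\cD\le\Lambda^2+C_\Lambda\E\|\zeta\|_{X_\tau}^2\le\Lambda^2+C_\Lambda\epsilon(\lambda)\cD .
\]
For $\lambda$ large, independently of $R$, we obtain $\cD\le2\Lambda^2$. By the same two
results, $\E\int_0^\tau\|E^i\zeta\|^2\dd t$ is bounded uniformly in $R$. As $R\to\infty$,
monotone convergence gives $\E\int_0^\tau\|wE^if^i\|^2\dd t<\infty$.

\emph{Step 2: the difference.} Take $\xi=f^1-f^2$, $F=E^1f^1-E^2f^2$ and $\varpi=w$. By
Step 1, $\cD$ is finite. We have
\[
\tilde F=E^1\zeta+wf^2\,(K*\rho_{\zeta/w}).
\]
Lemma \ref{prod} and \eqref{key2} give
$\cD\le\|w\xi_0\|_{\cH^{-\alpha}}^2+C_\Lambda\epsilon(\lambda)\cD$. For large $\lambda$ it
follows that $\cD\le2\|w\xi_0\|_{\cH^{-\alpha}}^2$. Estimate \eqref{key1}, applied with the
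stopping times $t\wedge\tau$, now gives \eqref{stab}.
\end{proof}

\subsection{Smooth approximations and the collisionless limit}\label{s:gk}

\begin{proof}[Proof of Theorem \ref{main}, except for \eqref{conv}]
Pathwise uniqueness follows from \eqref{stab} and the weak continuity of paths. Let $f^i$ be
regularized solutions as in Theorem \ref{ex}, with limiting datum $f_0\in\cX_m$. The proof of
that theorem applies jointly to any two subsequences. Each joint limit is a pair of solutions
with the same filtration, noise and datum, so it is concentrated on the diagonal. The
Gy\"ongy--Krylov lemma \cite[Lemma 1.1]{GK} states that this property implies convergence in
probability. Hence $f^i$ converges in probability in $C([0,T];\cM)$, and the limit is a
strong solution. The bound in $\cX_m$ follows from \eqref{energy} and Theorem \ref{apr} with
$\tau=T$.

Now let $f^i$ be the solutions of \eqref{SVP} with data $(\nu_i,f_0^i)$. Choose
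$\delta_i\to0$ so small that the corresponding regularized solution is within $1/i$ of $f^i$,
in a metric for convergence in probability. The previous paragraph then shows that
$f^i\to f$ in probability in $C([0,T];\cM)$.
\end{proof}

\section{Anomalous entropy production and sharp regularity}\label{s:an}

Let $f$ be the solution just constructed, for some $\nu\in[0,1]$. In this section constants
may also depend on an upper bound for $\|f_0\|_{\cX_m}$. For $A\ge A_0$ put
\[
\Psi_A=A^{1-\gamma}P_A,\qquad\Psi_A^0=(A/N_A)^{1-\gamma},\qquad
e(t)=\E\|f_t\|^2,\qquad d_A(t)=\E\int D_A|\hat f_t|^2 .
\]
Both multipliers are bounded uniformly in $A$ and tend to $1$ as $A\to\infty$. The next lemma
shows that the self-consistent field carries little flux to high frequencies.

\begin{lemma}\label{cascade}
There is $\theta\in(4\gamma-1,1)$ such that, for $\psi\in\{\Psi_A,\Psi_A^0\}$ and
$0\le t_0<t_1\le T$,
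\begin{equation}\label{budget}
\Big[\E\int\psi|\hat f_t|^2\Big]_{t_0}^{t_1}
+\E\int_{t_0}^{t_1}\!\!\int\big(2\nu|\eta|^2\psi-\cL\psi\big)|\hat f|^2=O(A^{\gamma-\theta}).
\end{equation}
In particular,
\begin{equation}\label{besov}
\int_0^Td_A(t)\dd t\lesssim A^{\gamma-1}.
\end{equation}
\end{lemma}

\begin{proof}
For $0<\alpha<1/4$ we have $\frac{18}{11-8\alpha}<\min(2,\frac{5+16\alpha}3)$. We can thus
choose $p$ with $\frac{18}{11-8\alpha}<p<\min(2,1+\frac m3)$. Then $\theta=4-6/p$ lies in
$(4\gamma-1,1)$. Let $q=3/(2+\theta)\in(1,3/2)$, so that $2/p+1/q=2$. By scaling,
$\|K-K(\cdot-y)\|_{L^q}=C|y|^\theta$. Young's inequality gives
\begin{equation}\label{young}
\int\rho_f(x)\,|E(x)-E(x-y)|\dd x\lesssim|y|^\theta\|\rho_f\|_{L^p}^2 .
\end{equation}
By Theorem \ref{uniq}, Lemma \ref{bal} applies up to $t\wedge\tau_\Lambda$, with $\zeta=f$,
$g=-Ef$, and with $\lambda$, $g_0$, $h$ equal to zero. Let $\Xi$ be the convolution kernel of
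$\psi$. It is real and even, so $\nabla_v\Xi$ is odd and
\[
\cR=2\jb{Ef,\nabla_v\Xi*f}
=\iint\big(E(x)-E(x')\big)\cdot\nabla_v\Xi(x-x',v-v')\,f(x,v)f(x',v').
\]
Bound $f(x',v')$ by $\|f_0\|_{L^\infty}$. Then \eqref{young} and Lemma \ref{kernel} give
$|\cR|\lesssim A^{\gamma-\theta}\|\rho_f\|_{L^p}^2$. By \eqref{interp} and Theorem \ref{apr},
$\E\sup_t\|\rho_{f_t}\|_{L^p}^2\lesssim1$. Letting $\Lambda\to\infty$ proves \eqref{budget}.
Estimate \eqref{besov} follows, because $-\cL\Psi_A\asymp A^{1-\gamma}D_A$ and
$\theta>4\gamma-1>\gamma$.
\end{proof}

\begin{proof}[Proof of \eqref{conv}]
By \eqref{DA} and \eqref{besov},
\begin{equation}\label{hf}
\E\int_0^T\!\!\int_{N\ge2A}|\hat f|^2\lesssim A^{\gamma-1},
\end{equation}
and the same holds for $f^i$, uniformly in $i$. By Section \ref{s:gk},
$\hat f_t^i(k,\eta)\to\hat f_t(k,\eta)$ in probability for all $t,k,\eta$. These transforms
are uniformly bounded, so they converge in $L^2(\Omega\times(0,T)\times\{N\le2A\})$. It
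remains to let $A\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anom}]
Split $[t_0,t_1]$ into three consecutive intervals $I_1,I_2,I_3$ of equal length.

\emph{Part a).} Let $\nu=0$. Letting $A\to\infty$ in \eqref{budget} shows that $e$ is
nonincreasing. Next,
\[
0\le1-\Psi_A^0\le1-\frac{A^2}{N_A^2}\le D_A,\qquad
|\Psi_A-\Psi_A^0|\le\frac{|k|}{N_A}\frac{|\eta|}{N_A^\gamma}\le D_A .
\]
Hence $\E\int\Psi_A|\hat f_t|^2=e(t)+O(d_A(t))$. Suppose that $e(t_0)=e(t_1)$, so that $e$ is
constant on $[t_0,t_1]$. For $t\in I_1$ and $t'\in I_3$, identity \eqref{budget} on $[t,t']$
gives
\[
A^{1-\gamma}\int_{I_2}d_A\lesssim d_A(t)+d_A(t')+A^{\gamma-\theta}.
\]
Average over $t$ and $t'$, and use \eqref{besov} and $\theta<1$. With a constant depending on
$t_1-t_0$, we find
\[
A^{2\gamma}\int_{I_2}d_A\le CA^{4\gamma-1-\theta}\longrightarrow0 .
\]
But $A^{2\gamma}D_A\ge|\eta|^2(A/N_A)^{2\gamma}\to|\eta|^2$. By Fatou's lemma,
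$\E\int_{I_2}\int|\eta|^2|\hat f|^2=0$. Thus $f=0$ a.e.\ on $\Omega\times I_2$, which
contradicts the conservation of mass.

\emph{Part b).} Let $\nu>0$ and write $e^\nu(t)=\E\|f_t^\nu\|^2$. Use \eqref{budget} with
$\Psi_A^0\uparrow1$. By Lemma \ref{lyap},
$0\le-\cL\Psi_A^0\lesssim A^{-2\alpha}|\eta|^2$. The lower bound and monotone convergence
show that $\nabla_vf^\nu$ is square integrable. The upper bound then shows that the term
containing $\cL$ vanishes in the limit. Therefore $e^\nu$ is nonincreasing, and
\[
2\nu\,\E\int_{t_0}^{t_1}\|\nabla_vf^\nu\|^2\dd t=e^\nu(t_0)-e^\nu(t_1)
\ge\frac1{|I_1|}\Big(\int_{I_1}e^\nu-\int_{I_3}e^\nu\Big).
\]
By \eqref{conv}, $e^\nu\to e^0$ in $L^1(0,T)$. By part a), the right side has a positive
limit.

\emph{Part c).} Since $(1-\gamma)/2=(1-\alpha)/3$, the uniform bound follows by summing
\eqref{hf} over dyadic $A$. For the last claim let $\nu=0$. By \eqref{DA} and
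$2\gamma>1-\gamma$, we have $|\cL\Psi_A|\lesssim N^{1-\gamma}$, and $\cL\Psi_A\to0$
pointwise. If $f$ belonged to $L^2(\Omega\times(t_0,t_1);\cH^{(1-\gamma)/2})$, dominated
convergence in \eqref{budget} would give $e(t_0)=e(t_1)$. This contradicts part a).
\end{proof}

\appendix
\section{Some useful lemmas}\label{app}

\begin{lemma}\label{mart}
In the notation of Section \ref{s:apr}, let $(\fm^i)$ be a countable family of continuous
local martingales starting from $0$. If $\sum_i[\fm^i]_\tau^{q/2}\preceq1$ for some $q\ge2$,
then $\sup_i\sup_{t\le\tau}|\fm^i_t|\preceq1$.
\end{lemma}

\begin{proof}
For $p\ge q$, the BDG inequality gives
\[
\E\sup_{i,\,t\le\tau}|\fm_t^i|^p\le C_p\sum_i\E[\fm^i]_\tau^{p/2}
\le C_p\,\E\Big(\sum_i[\fm^i]_\tau^{q/2}\Big)^{p/q}.\qedhere
\]
\end{proof}

\begin{lemma}\label{jump}
The following hold uniformly in $A\ge1$ and $\eps_1$.
\begin{enumerate}
\item[i)] If $|\psi|+N_A|\nabla_k\psi|\le N_A^{\gamma-1}$, then
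$|\cJ\psi|\lesssim|\eta|^2N_A^{-2\gamma}$.
\item[ii)] Let $\phi=F(N_A)$, where $F>0$ is nonincreasing and $tF(t)$ is nondecreasing. Then
$\sum_j\|\phi\,\eta\cdot\widehat{\sigma_j\zeta}\|^2\lesssim\|\phi\,|\eta|\,\hat\zeta\|^2$ for
$\zeta\in L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $n=N_A(k,\eta)$ and $n'=N_A(k+l,\eta)$. Then $|n-n'|\le|l|$ and $n'\ge|k+l|$. Separating
the regions $|k+l|\ge n$ and $|k+l|<n$, we get
\begin{equation}\label{far}
\int_{|l|>n/2}\Big(1+\frac n{n'}\Big)^2\frac{\dd l}{|l|^{3+2\alpha}}
\lesssim n^{-2\alpha}+n^{-1-2\alpha}\int_{|k'|<n}\frac{\dd k'}{|k'|^2}\lesssim n^{-2\alpha}.
\end{equation}
In i), the increment of $\psi$ is $O(|l|n^{\gamma-2})$ for $|l|\le n/2$, and it is
$O(n^{\gamma-1}(1+n/n'))$ otherwise. Each region contributes
$O(|\eta|^2n^{\gamma-1-2\alpha})=O(|\eta|^2n^{-2\gamma})$. In ii), we have
$F(n')\le(1+n/n')F(n)$, so \eqref{far} gives
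$\int\jb l^{-3-2\alpha}F(n')^2\dd l\lesssim F(n)^2$. The claim follows from \eqref{N2}.
\end{proof}

\begin{lemma}\label{kernel}
Let $\Xi$ be the convolution kernel of $\Psi_A$ or of $\Psi_A^0$. For $\theta\in[0,1]$,
\[
\int|x|^\theta|\nabla_v\Xi|\dd x\dd v\lesssim A^{\gamma-\theta}.
\]
\end{lemma}

\begin{proof}
Both symbols are fixed functions of $(k/A,\eta/A^\gamma)$, so it is enough to prove finiteness
for $A=1$. We have
\[
N_1^{\gamma-1}=c\int_0^\infty t^{-\frac{1+\gamma}2}e^{-tN_1^2}\dd t,\qquad
\frac{k\cdot\eta}{N_1^2}=\int_0^\infty k\cdot\eta\,e^{-tN_1^2}\dd t .
\]
The kernel of $e^{-tN_1^2}$ is the product of $e^{-t}$, the heat kernel in $x$, and
$t^{-3\gamma/2}H(t^{-\gamma/2}v)$, where $H$ has symbol $e^{-|\eps_1\eta|^{2/\gamma}}$. This
symbol times any polynomial lies in $H^2(\R^3)$, so all derivatives of $H$ are integrable.
Each of the two terms therefore contributes at most
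$C\int_0^\infty e^{-t}t^{\theta/2-1/2-\gamma}\dd t$, which is finite because $\gamma<1/2$.
\end{proof}

\end{document}
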